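\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\KL}[2]{D_{\mathrm{KL}}(#1\,\|\,#2)}
\newcommand{\ent}{\mathrm{H}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Bohr}{\mathrm{Bohr}}

\title{A Counterexample to the Two-Summand\\ Polynomial Bogolyubov Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
The polynomial Bogolyubov conjecture, in the two-summand form proposed by Green, asserts that if $A\subseteq\F_2^n$ has density $2^{-d}$, then $A+A$ contains $99\%$ of a coset of codimension $O(d)$. This is known with codimension $O(d^3)$. We show that the conjecture is false. Specifically, we give sets of density at least $2^{-d}$ for which $A+A$ occupies at most a $2^{-\sqrt d}$ fraction of every coset of codimension up to $cd\sqrt{\log d}$. The same bound holds if the coset is replaced by the sum of three independent samples from arbitrary sets of the same density as the coset. A similar construction rules out Bohr sets of rank $O(d)$ in cyclic groups of prime order. The conjecture for three or more summands remains open.
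\end{abstract}

\section{Introduction}

Bogolyubov's lemma says that a few iterated sums of a dense set contain a large subspace. The polynomial Bogolyubov conjecture predicts that the codimension of this subspace can be logarithmic in the density. (See \cite{HKL26,PRS26} for its history and applications.) For two summands, Green~\cite{Gre07} proposed the following form.

\begin{conjecture}\label{conj:main}
There is a constant $C$ such that, for every $d\ge1$ and every $A\subseteq\F_2^n$ of density at least $2^{-d}$, the sumset $A+A$ contains at least $99\%$ of some affine subspace of codimension at most $Cd$.
\end{conjecture}

If $A+A$ contains more than half of a coset of $V$, then $V\subseteq A+A+A+A$, so Conjecture~\ref{conj:main} would give the familiar four-summand version. The argument of Sanders~\cite{San12} proves the statement with $O(d^4)$ in place of $Cd$. A recent theorem of Hosseini, Kelley and Lovett~\cite[Theorem 2]{HKL26} gives $O(d^3)$; see also the independent work of Fei~\cite{Fei26}. In the other direction, a subspace shows that codimension about $d$ is needed, and we know of no earlier superlinear lower bound. Our first theorem provides one.

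\begin{theorem}\label{thm:coset}
Conjecture~\ref{conj:main} is false. More precisely, there is $c>0$ such that for every sufficiently large $d$, and every $n$ sufficiently large in terms of $d$, some $A\subseteq\F_2^n$ of density at least $2^{-d}$ satisfies
\[
|(A+A)\cap V|\le 2^{-\sqrt d}\,|V|
\]
for every affine subspace $V$ of codimension at most $cd\sqrt{\log d}$.
\end{theorem}

The failure is not caused by the rigidity of subspaces. The uniform distribution on a coset is, for any $k$, the sum of $k$ independent samples from cosets of the same size. One could therefore weaken the conjecture by asking only that $A+A$ capture a noticeable part of the sum of several dense sets, as in the intermediate step of Sanders' proof. Our main result shows that this is already impossible for three sets.

\begin{theorem}\label{thm:three}
For every $C\ge1$ there is $\delta\ge2^{-O(C^2)}$ with the following property. For every $d\ge2$ and every sufficiently large $n$, there is $A\subseteq\F_2^n$ of density at least $2^{-d}$ such that, whenever $\bX_1,\bX_2,\bX_3$ are independent and each is uniform on a set of density at least $2^{-Cd}$,
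\[
\Pr[\bX_1+\bX_2+\bX_3\in A+A]\le2^{-\delta d}.
\]
\end{theorem}

\noindent
The number three is clearly the best possible. Together with the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT25}, for which we use the exponent obtained by Liao~\cite{Lia24}, Theorem~\ref{thm:three} also rules out approximate subspaces.

\begin{corollary}\label{cor:doubling}
For every $C\ge1$ there is $\delta\ge2^{-O(C^2)}$ such that, for every $d\ge2$ and every sufficiently large $n$, some $A\subseteq\F_2^n$ of density at least $2^{-d}$ satisfies
\[
|(A+A)\cap T|\le2K^9\,2^{-\delta d}\,|T|
\]
for every $K\ge1$ and every $T\subseteq\F_2^n$ of density at least $2^{-Cd}$ with $|T+T|\le K|T|$.
\end{corollary}

In $\Z_P=\Z/P\Z$ the role of subspaces is played by the Bohr sets
\[
\Bohr(\Gamma,\rho):=\{x\in\Z_P:\|\gamma x/P\|\le\rho\text{ for all }\gamma\in\Gamma\},\qquad\Gamma\subseteq\Z_P.
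\]
Here the analogue of Conjecture~\ref{conj:main} fails for rank $O(d)$, even if the radius may be an arbitrary function of $d$.

\begin{theorem}\label{thm:cyclic}
For every $C\ge1$ there is $\delta\ge2^{-O(C^2\log^3(2C))}$ with the following property. For every $d\ge4$, every $0<\rho\le1/2$ and every sufficiently large prime $P$, there is a set $A=-A\subseteq\Z_P$ of density at least $2^{-d}$ which satisfies the conclusion of Theorem~\ref{thm:three}, and such that
\[
|(A+A)\cap(t+\Bohr(\Gamma,\rho'))|\le2^{1-\delta d}\,|\Bohr(\Gamma,\rho')|
\]
whenever $t\in\Z_P$, $|\Gamma|\le Cd$ and $\rho'\ge\rho$.
\end{theorem}

We do not settle whether $kA$ contains a subspace of codimension $O(d)$ for some fixed $k\ge3$ (see \cite[Conjecture 1]{HKL26}). Our sets say nothing about that question, since in $\F_2^n$ they satisfy $A+A+A=\F_2^n$. For two summands, the correct codimension lies between $d\sqrt{\log d}$ and $d^3$ up to constants, and we do not determine it.

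\paragraph{Notation.} We write $\log$ for the binary logarithm and $\ln$ for the natural one. Random variables are set in bold, $\ent$ is Shannon entropy, and $D_{\mathrm{KL}}$ is Kullback--Leibler divergence; the facts we need about it are collected in Appendix~\ref{app:KL}. The letter $U$ stands for the uniform distribution on the finite set under discussion. For $\bX$ taking values in a finite set $\Omega$, its \emph{deficiency} is
\[
\Delta(\bX):=\log\Big(|\Omega|\cdot\max_{x}\Pr[\bX=x]\Big).
\]
Thus a variable that is uniform on a set of density $2^{-s}$ has deficiency $s$. We write $|x|$ for Hamming weight, $\dist$ for Hamming distance, and $\|\cdot\|$ for the distance to $0$ in $\T=\mathbb{R}/\Z$.

\section{Recap of Niveau Sets}\label{sec:recap}

Our building block is the niveau set of Ruzsa~\cite{Ruz91}, which in $\F_2^m$ is a Hamming ball (see Green's survey~\cite{Gre05}). We include the short calculation in order to fix the constants.

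\begin{lemma}\label{lem:ball}
Let $r\ge1$ be an integer, $m=4r^2$, and $B=\{x\in\F_2^m:|x|\le(m-r)/2\}$. Then $B$ has density at least $1/4$, and every element of $B+B$ is at Hamming distance at least $r$ from the all-ones vector.
\end{lemma}
\begin{proof}
Elements of $B+B$ have weight at most $m-r$, which is the second claim. For the first, put $p=2^{-m}\binom{m}{m/2}\le1/\sqrt m=1/(2r)$. The vectors of weight less than $m/2$ have density $(1-p)/2$. At most $(r-1)/2$ weights lie strictly between $(m-r)/2$ and $m/2$, and each accounts for density at most $p$. So $B$ has density at least $1/2-rp/2\ge1/4$.
\end{proof}

An affine subspace of codimension less than $r$ projects onto some $m-r+1$ of the coordinates, so it contains a vector with fewer than $r$ zeros. It is therefore not contained in $B+B$. This is the standard reason for asking only for $99\%$ in Conjecture~\ref{conj:main}. The obstruction looks harmless, because $B+B$ misses only a tiny proportion of $\F_2^m$.

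It is no longer harmless after taking a power. Let $A=B^N$, which has density at least $4^{-N}$, and let $\bY$ be uniform on an affine subspace $V\subseteq(\F_2^m)^N$ of codimension at most $rN/2$. Reveal the $N$ blocks of $\bY$ in order. Given the earlier blocks, the $j$th block is uniform on a coset of a subspace $V_j\le\F_2^m$ that does not depend on their values, and the codimensions of the $V_j$ add up to that of $V$. At least $N/2$ of the $V_j$ thus have codimension less than $r$. Each of the corresponding blocks falls outside $B+B$ with conditional probability at least $2^{-m}$, so
\[
\Pr[\bY\in A+A]\le(1-2^{-m})^{N/2}.
\]
Taking $r$ large and then $N\to\infty$ already refutes Conjecture~\ref{conj:main}.

Products of niveau sets have appeared before. Croot, Ruzsa and Schoen~\cite{CRS07} used Ruzsa's sets digit by digit to build sparse sets of integers whose sumsets contain no long arithmetic progressions. Hosseini, Kelley and Lovett~\cite[Theorem 4]{HKL26} used powers of the ball $\{|x|<m/2\}$, with $m$ odd, to show that convolutions need not be almost periodic along any subspace of codimension $O(d)$. Their result concerns the convolution and not its support: their set has density $2^{-N}$, and its sumset does contain a subspace of codimension $N$.

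For Theorems~\ref{thm:three} and~\ref{thm:cyclic} we need a version of the argument above that uses no linear structure. There are two changes. First, the additivity of codimension is replaced by the chain rule for divergence. We apply it after conditioning on the event whose probability we want to bound, as in the work of Marton~\cite{Mar96} and Raz~\cite{Raz98}. Second, the vector with few zeros is found by coupling the three summands one coordinate at a time. This is Marton's coupling method, and the statement it gives is a counterpart for sums of Talagrand's inequality on control by several points~\cite{Tal95}, which Dembo~\cite{Dem97} proved by coupling.

\section{Counterexample for Threefold Sums}\label{sec:three}

We state the main estimate over an arbitrary alphabet, because Section~\ref{sec:cyclic} needs that generality. Throughout this section $\Sigma$ is a finite Abelian group of order $q\ge2$, and $m,r,N$ are positive integers.

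\begin{lemma}\label{lem:main}
Fix $z\in\Sigma^m$, and let $Y\subseteq(\Sigma^m)^N$ consist of the vectors each of whose $N$ blocks is at Hamming distance at least $r$ from $z$. If $\bX_1,\bX_2,\bX_3$ are independent random variables on $(\Sigma^m)^N$ with $\Delta(\bX_1)+\Delta(\bX_2)+\Delta(\bX_3)\le rN/8$, then
\[
\Pr[\bX_1+\bX_2+\bX_3\in Y]\le2^{-N/(9q^{4m})}.
\]
\end{lemma}

\noindent
All of our results in $\F_2^n$ follow quickly from it.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take $r=\lceil96C\rceil$, $m=4r^2$ and $N=\lfloor d/2\rfloor\ge d/4$, and let $B$ be as in Lemma~\ref{lem:ball}. For $n\ge mN$ put $A=B^N\times\F_2^{n-mN}$, which has density at least $4^{-N}\ge2^{-d}$. The projection of each $\bX_i$ to the first $mN$ coordinates has deficiency at most $Cd$, and $3Cd\le12CN\le rN/8$. By Lemma~\ref{lem:ball}, the projection of $A+A$ lies in the set $Y$ of Lemma~\ref{lem:main}, with $\Sigma=\F_2$ and $z$ the all-ones vector. The theorem follows with $\delta=2^{-16r^2}/36$.
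\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coset}]
Let $\kappa$ be an absolute constant such that $\delta\ge2^{-\kappa C^2}$ in Theorem~\ref{thm:three}, and take $C=\sqrt{(\log d)/(2\kappa)}$. For large $d$ we have $C\ge1$ and $\delta d\ge\sqrt d$. Given an affine subspace $V=t+V_0$ of codimension at most $Cd$, let $\bX_1$ be uniform on $V$ and let $\bX_2,\bX_3$ be uniform on $V_0$. Their sum is uniform on $V$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:doubling}]
Take $A$ and $\delta\le1$ from Theorem~\ref{thm:three}, applied with $C+1$ in place of $C$. The claim is trivial if $2K^9\ge2^d$, so suppose otherwise. Liao's theorem~\cite{Lia24} states that a set $T\subseteq\F_2^n$ with $|T+T|\le K|T|$ lies in the union of at most $2K^9$ cosets of a subspace $V$ with $|V|\le|T|$. In particular $|V|\ge|T|/(2K^9)$, so $V$ has density at least $2^{-(C+1)d}$. As in the previous proof, each coset of $V$ meets $A+A$ in at most $2^{-\delta d}|V|\le2^{-\delta d}|T|$ points. Now sum over the cosets.
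\end{proof}

Lemma~\ref{lem:main} rests on the following statement about a single block.

\begin{lemma}\label{lem:block}
Let $\nu_1,\nu_2,\nu_3$ be distributions on $\Sigma^m$ with $\sum_i\KL{\nu_i}{U}\le r/4$. For $z\in\Sigma^m$ let
\[
S=\{(x_1,x_2,x_3)\in(\Sigma^m)^3:\dist(x_1+x_2+x_3,z)<r\}.
\]
Then $(\nu_1\otimes\nu_2\otimes\nu_3)(S)\ge p_0$, where $p_0:=q^{-4m}/4$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $\mu$ be the joint distribution of $(\bX_1,\bX_2,\bX_3)$. We may assume that the event $\bX_1+\bX_2+\bX_3\in Y$ has positive probability $2^{-\lambda}$. Let $\pi$ be $\mu$ conditioned on this event. No point has $\pi$-mass larger than $2^\lambda$ times its $\mu$-mass, so
\begin{equation}\label{eq:global}
\KL{\pi}{\mu}=\lambda,\qquad\KL{\pi}{U}\le\lambda+rN/8.
\end{equation}

Fix $1\le j\le N$, and let $w$ be a value of the first $j-1$ blocks of all three variables that has positive probability under $\pi$. Write $\pi_{j,w}$ and $\mu_{j,w}$ for the distributions of the triple of $j$th blocks given $w$, under $\pi$ and $\mu$ respectively. Since the $\bX_i$ are independent, $\mu_{j,w}$ is a product of three distributions on $\Sigma^m$. We claim that
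\begin{equation}\label{eq:local}
\frac1{p_0}\KL{\pi_{j,w}}{\mu_{j,w}}+\frac4r\KL{\pi_{j,w}}{U}\ge1.
\end{equation}
This is clear if $\KL{\pi_{j,w}}{U}>r/4$, so assume the opposite. Let $\nu_1,\nu_2,\nu_3$ be the marginals of $\pi_{j,w}$, and let $\nu$ be their product. Applying \eqref{eq:product} to the two product measures $U$ and $\mu_{j,w}$ gives
\[
\sum_i\KL{\nu_i}{U}\le\KL{\pi_{j,w}}{U}\le r/4,\qquad\KL{\pi_{j,w}}{\mu_{j,w}}\ge\KL{\pi_{j,w}}{\nu}.
\]
By the first inequality and Lemma~\ref{lem:block}, $\nu(S)\ge p_0$. On the other hand $\pi_{j,w}(S)=0$, by the definition of $Y$. So $\KL{\pi_{j,w}}{\nu}\ge p_0$ by \eqref{eq:null}, and the second inequality gives \eqref{eq:local}.

Now average \eqref{eq:local} over $w$ drawn from $\pi$, and sum over $j$. By the chain rule \eqref{eq:chain} and by \eqref{eq:global},
\[
N\le\frac1{p_0}\KL{\pi}{\mu}+\frac4r\KL{\pi}{U}\le(4q^{4m}+4)\lambda+\frac N2.
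\]
Since $q^{4m}\ge16$, we conclude that $\lambda\ge N/(8q^{4m}+8)\ge N/(9q^{4m})$.
\end{proof}

It remains to prove Lemma~\ref{lem:block}. The next lemma is the step that needs three summands. With two, the probability of missing the target would be a total variation distance, which can be as large as the square root of the divergence. With three, the first-order errors can be cancelled.

\begin{lemma}\label{lem:coupling}
For any distributions $\sigma_1,\sigma_2,\sigma_3$ on $\Sigma$ and any $a\in\Sigma$, there are jointly distributed $\bX_1,\bX_2,\bX_3$ with $\bX_i\sim\sigma_i$ and
\[
\Pr[\bX_1+\bX_2+\bX_3\ne a]\le2\sum_i\KL{\sigma_i}{U}.
\]
\end{lemma}
\begin{proof}
All densities and averages in this proof are with respect to uniform measure. Let $f_i=q\sigma_i$ be the density of $\sigma_i$, and define
\[
e_i:=\E\,(\tfrac23-f_i)_+,\qquad g_i:=\frac23+\frac{(f_i-\frac23)_+}{1+3e_i}.
\]
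As $\E\,(f_i-\frac23)_+=\frac13+e_i$, the function $g_i$ is a probability density, and $g_i\ge\frac23$. Also $(g_i-f_i)_+=(\frac23-f_i)_+$, so the total variation distance between $f_i$ and $g_i$ is $e_i$.

On the set $\{(y_1,y_2,y_3):y_1+y_2+y_3=a\}$ consider the function
\[
g_1(y_1)+g_2(y_2)+g_3(y_3)-2,
\]
which is non-negative. Under the uniform measure on this set, any two coordinates are independent and uniform. So the conditional average of the function given $y_i$ is $g_i(y_i)$. It is therefore the density of a triple $(\bY_1,\bY_2,\bY_3)$ that always sums to $a$, and in which $\bY_i$ has density $g_i$. For each $i$, sample $\bX_i\sim\sigma_i$ given $\bY_i$ from a maximal coupling, so that $\Pr[\bX_i\ne\bY_i]=e_i$. Then the $\bX_i$ sum to $a$ except with probability at most $e_1+e_2+e_3$.

Finally we bound $e_i$. The function $t\ln t-t+1$ is non-negative for $t\ge0$. On $[0,1]$ it is at least $(1-t)^2/2$, because it vanishes to first order at $1$ and has second derivative at least $1$. Moreover $(1-t)^2-\frac43(\frac23-t)=(t-\frac13)^2\ge0$. Hence $(\frac23-t)_+\le\frac32(t\ln t-t+1)$ for all $t\ge0$, and
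\[
e_i\le\tfrac32\,\E\,[f_i\ln f_i]=\tfrac32\ln2\cdot\KL{\sigma_i}{U}\le2\KL{\sigma_i}{U}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
We generate $\bX_1,\bX_2,\bX_3\in\Sigma^m$ one coordinate at a time. At step $\ell$, let $\sigma_i$ be the distribution under $\nu_i$ of the $\ell$th coordinate, given the coordinates of $\bX_i$ chosen so far. Draw the three $\ell$th coordinates from the coupling of Lemma~\ref{lem:coupling} with $a=z_\ell$. Then $\bX_i\sim\nu_i$ for each $i$. Summing the bound of Lemma~\ref{lem:coupling} over $\ell$ and using the chain rule \eqref{eq:chain}, we get
\[
\E\,\dist(\bX_1+\bX_2+\bX_3,z)\le2\sum_i\KL{\nu_i}{U}\le r/2.
\]
By Markov's inequality, the joint distribution $\omega$ of $(\bX_1,\bX_2,\bX_3)$ satisfies $\omega(S)\ge1/2$.

Let $\nu=\nu_1\otimes\nu_2\otimes\nu_3$. By \eqref{eq:event},
\[
\frac12\log\frac1{\nu(S)}-1\le\KL{\omega}{\nu}=\sum_i\ent(\bX_i)-\ent(\bX_1,\bX_2,\bX_3)\le\ent(\bX_2)+\ent(\bX_3)\le2m\log q,
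\]
which rearranges to $\nu(S)\ge q^{-4m}/4$.
\end{proof}

\section{Counterexample for Bohr Sets}\label{sec:cyclic}

In this section we prove Theorem~\ref{thm:cyclic}. We map $\Z_P$ to a torus, pull back a power of a niveau set, and round the torus to $\Z_q^n$ so that Lemma~\ref{lem:main} applies. We begin with Ruzsa's construction~\cite{Ruz91} in the form that we need.

\begin{lemma}\label{lem:torus}
Let $r\ge1$ be an integer, $m=32r^2$ and $q=320r$. Put $\phi(x)=\sum_{i=1}^m\cos(2\pi x_i)$ and $B=\{x\in\T^m:\phi(x)>2r\}$. Then $B$ is open, $B=-B$, and $B$ has measure at least $3/32$. Every $y\in B+B$ has at least $r$ coordinates with $\|y_i-\frac12\|>3/q$.
\end{lemma}
\begin{proof}
We have $\E\phi^2=m/2=16r^2$ and $\E\phi^4=\frac38m+\frac34m(m-1)\le3(m/2)^2$. By the Paley--Zygmund inequality, $\phi^2>4r^2$ with probability at least $(3/4)^2/3=3/16$. Adding $\frac12$ to every coordinate changes the sign of $\phi$, so $B$ has measure at least $3/32$.

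Suppose $y=x+x'$ with $x,x'\in B$. Then
\[
4r<\phi(x)+\phi(x')\le2\sum_i|\cos(\pi y_i)|\le2\sum_i\min\{1,\pi\|y_i-\tfrac12\|\}.
\]
If fewer than $r$ coordinates had $\|y_i-\frac12\|>3/q$, the right side would be at most $2r+6\pi m/q=2r+0.6\pi r<4r$.
\end{proof}

For integers $n,L\ge2$ and a prime $P>L^n$, define a homomorphism $\theta:\Z_P\to\T^n$ by $\theta_i(x)=L^{i-1}x/P$. Define its rounding $\bar\theta:\Z_P\to\Z_q^n$ by letting $\bar\theta_i(x)=a$ when $\theta_i(x)\in[a/q,(a+1)/q)$. The frequencies have no short relations:
\begin{equation}\label{eq:free}
\sum_{i=1}^nu_iL^{i-1}\not\equiv0\pmod P\qquad\text{for all }u\in\Z^n\text{ with }0<\|u\|_\infty<L.
\end{equation}
Indeed the sum is a non-zero integer, because its last non-zero term dominates the others, and its absolute value is less than $L^n$. We will also use the standard bound $|\Bohr(\Gamma,\eta)|\ge\eta^{|\Gamma|}P$ for $0<\eta\le1/2$ (see \cite[Section 4.4]{TV06}).

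The next lemma says that, after rounding, the deficiency of a Bohr set is controlled by its rank and not by its radius.

\begin{lemma}\label{lem:bohr}
Fix integers $n,q\ge2$ and $k\ge1$, and fix $0<\eta<1/2$. If $L$ is sufficiently large, then the following holds for every prime $P>L^n$. For every $t\in\Z_P$ and every $\Gamma\subseteq\Z_P\setminus\{0\}$ with $|\Gamma|\le k$, a variable $\bX$ that is uniform on $t+\Bohr(\Gamma,\eta)$ satisfies
\[
\Delta(\bar\theta(\bX))\le|\Gamma|\log q+2.
\]
\end{lemma}
\begin{proof}
Put $\xi=\eta^k/(2^{k+1}k)$. Choose real trigonometric polynomials $\psi,\chi$ on $\T$ with
\[
1_{[-\eta,\eta]}\le\psi\le2,\qquad\int\psi\le2\eta+\xi,\qquad1_{[0,1/q]}\le\chi,\qquad\int\chi\le2^{1/n}/q.
\]
Let $M\ge1$ bound their degrees. These choices do not depend on $L$, so we may assume $P>\max\{M,1/\xi\}$.

Let $s=|\Gamma|$, let $\beta\ge\eta^k$ be the density of $\Bohr(\Gamma,\eta)$, and put $\Psi(x)=\prod_{\gamma\in\Gamma}\psi(\gamma x/P)$. Replacing the factors one at a time gives
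\[
0\le\Psi(x)-1_{\Bohr(\Gamma,\eta)}(x)\le2^k\sum_{\gamma\in\Gamma}(\psi-1_{[-\eta,\eta]})(\gamma x/P).
\]
Each $\gamma$ is invertible modulo $P$, so each summand has average at most $\xi+1/P\le2\xi$ over $x\in\Z_P$. Therefore
\begin{equation}\label{eq:Psi}
\E_x\Psi(x)\le\beta+\eta^k\le2\beta.
\end{equation}

Call $u\in\Z^n$ \emph{resonant} if $\|u\|_\infty\le M$ and $\sum_iu_iL^{i-1}\equiv\sum_{\gamma}v_\gamma\gamma\pmod P$ for some $v\in\Z^\Gamma$ with all entries at most $M$ in absolute value. We claim that the resonant vectors span a real space of dimension at most $s$. If not, take linearly independent resonant vectors $u^{(0)},\dots,u^{(s)}$, with corresponding $v^{(0)},\dots,v^{(s)}\in\Z^\Gamma$. There are integers $c_j$, not all zero, with $\sum_jc_jv^{(j)}=0$. Only finitely many tuples $(v^{(j)})$ are possible, so the $c_j$ can be bounded in terms of $k$ and $M$. For large $L$, the non-zero vector $\sum_jc_ju^{(j)}$ then contradicts \eqref{eq:free}.

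Extend a basis of this span to a basis of $\mathbb{R}^n$ by standard basis vectors. We obtain a set $I\subseteq\{1,\dots,n\}$ with $|I|\ge n-s$ that supports no non-zero resonant vector. For any $a\in\Z_q^n$,
\[
\beta\Pr[\bar\theta(\bX)=a]\le\E_x\Big[\Psi(x)\prod_{i\in I}\chi\big(\theta_i(x+t)-a_i/q\big)\Big].
\]
Expand the product over $I$ into characters, indexed by the vectors $u$ supported on $I$ with $\|u\|_\infty\le M$. The non-zero ones are not resonant, so their characters are orthogonal to $\Psi$. By \eqref{eq:Psi}, the right side equals
\[
\E_x\Psi(x)\cdot\Big(\int\chi\Big)^{|I|}\le2\beta\cdot2q^{s-n}.
\]
So $\Pr[\bar\theta(\bX)=a]\le4q^{s-n}$, as required.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
Let $r$ be the least positive integer with $r\ge192(C\log(320r)+1)$, so that $r=O(C\log(2C))$. Take $m,q,B$ from Lemma~\ref{lem:torus}, and set
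\[
N=\lfloor d/4\rfloor\ge d/8,\qquad n=mN,\qquad k=\lfloor Cd\rfloor,\qquad\delta=\frac{q^{-4m}}{72},\qquad\eta=\frac{2^{-\delta d}\rho^k}{8k}.
\]
Note that $\log(1/\delta)=O(C^2\log^3(2C))$. Choose $L$ large in terms of these parameters, let $P>L^n$ be prime, and define
\[
A:=\{x\in\Z_P:\theta(x)\in B^N\}.
\]
Clearly $A=-A$. The open set $B^N$ has measure at least $(3/32)^N>16^{-N}$, so its indicator is bounded below by a trigonometric polynomial of integral at least $16^{-N}$. Once $L$ exceeds the degree of this polynomial, \eqref{eq:free} shows that its average over $\theta(\Z_P)$ equals its integral. Hence $A$ has density at least $16^{-N}\ge2^{-d}$.

Suppose $x_1+x_2+x_3\in A+A$, and let $y=\theta(x_1+x_2+x_3)\in(B+B)^N$. If the $i$th coordinate of $\bar\theta(x_1)+\bar\theta(x_2)+\bar\theta(x_3)$ equals $q/2$, then $\|y_i-\frac12\|\le3/q$. By Lemma~\ref{lem:torus}, this sum therefore lies in the set $Y$ of Lemma~\ref{lem:main}, with $\Sigma=\Z_q$ and $z=(q/2,\dots,q/2)$. Our choice of $r$ gives
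\[
3(Cd\log q+2)\le3d(C\log q+1)\le rd/64\le rN/8.
\]
So Lemma~\ref{lem:main} shows that, for independent $\bX_1,\bX_2,\bX_3$ on $\Z_P$,
\begin{equation}\label{eq:transfer}
\Pr[\bX_1+\bX_2+\bX_3\in A+A]\le2^{-\delta d}\qquad\text{if }\ \Delta(\bar\theta(\bX_i))\le Cd\log q+2\ \text{ for each }i.
\end{equation}
If $\bX_i$ is uniform on a set of density at least $2^{-Cd}$, then Lemma~\ref{lem:bohr} with $\Gamma=\emptyset$ gives $\Delta(\bar\theta(\bX_i))\le Cd+2$. This proves the statement about threefold sums.

Now let $R=\Bohr(\Gamma,\rho')$ with $|\Gamma|\le k$ and $\rho'\ge\rho$. We may assume $0\notin\Gamma$ and $P\ge1/\eta$. Let $h\in\Bohr(\Gamma,3\eta)$. Every $x\in R\setminus(R+h)$ satisfies $\rho'-3\eta<\|\gamma x/P\|\le\rho'$ for some $\gamma\in\Gamma$, so
\[
|R\setminus(R+h)|\le k(6\eta P+2)\le8k\eta P=2^{-\delta d}\rho^kP\le2^{-\delta d}|R|.
\]
We apply this with $h=\bX_1+\bX_2+\bX_3$, where the $\bX_i$ are independent and uniform on $\Bohr(\Gamma,\eta)$. Averaging gives
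\[
\frac{|(A+A)\cap(t+R)|}{|R|}\le2^{-\delta d}+\E_{x\in R}\Pr[(t+x+\bX_1)+\bX_2+\bX_3\in A+A].
\]
For each fixed $x$, all three summands are uniform on translates of $\Bohr(\Gamma,\eta)$. By Lemma~\ref{lem:bohr} and \eqref{eq:transfer}, the last probability is at most $2^{-\delta d}$. The total is at most $2^{1-\delta d}$.
\end{proof}

\appendix
\section{Basic Facts on Divergence}\label{app:KL}

For distributions $\pi,\mu$ on a finite set $\Omega$, let $\KL{\pi}{\mu}=\sum_x\pi(x)\log(\pi(x)/\mu(x))$, where terms with $\pi(x)=0$ are omitted. It is non-negative, and $\KL{\pi}{U}\le\log(|\Omega|\max_x\pi(x))$. The following facts are standard; see \cite[Chapter 2]{CT06}.

\paragraph{Chain rule.} Suppose $\Omega=\Omega_1\times\dots\times\Omega_N$. Let $\pi_{j,w}$ and $\mu_{j,w}$ be the distributions of the $j$th coordinate given that the earlier coordinates equal $w$. Then, with $w$ drawn from $\pi$,
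\begin{equation}\label{eq:chain}
\KL{\pi}{\mu}=\sum_{j=1}^N\E_w\KL{\pi_{j,w}}{\mu_{j,w}}.
\end{equation}

\paragraph{Product measures.} Suppose $\pi$ is a distribution on triples with marginals $\nu_1,\nu_2,\nu_3$. Expanding the logarithm shows that, for any distributions $\mu_1,\mu_2,\mu_3$,
\begin{equation}\label{eq:product}
\KL{\pi}{\mu_1\otimes\mu_2\otimes\mu_3}=\KL{\pi}{\nu_1\otimes\nu_2\otimes\nu_3}+\sum_i\KL{\nu_i}{\mu_i}.
\end{equation}

\paragraph{Events.} Let $S\subseteq\Omega$, $a=\pi(S)$ and $p=\mu(S)$. The log-sum inequality gives $\KL{\pi}{\mu}\ge a\log\frac ap+(1-a)\log\frac{1-a}{1-p}$. We use two consequences:
\begin{align}
\KL{\pi}{\mu}&\ge a\log(1/p)-1,\label{eq:event}\\
\KL{\pi}{\mu}&\ge\log\frac1{1-p}\ge p\qquad\text{if }a=0.\label{eq:null}
\end{align}
Also, if $\pi$ is $\mu$ conditioned on $S$, then $\KL{\pi}{\mu}=\log(1/p)$.

\end{document}
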